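\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{para}[theorem]{}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\Gamma}
\newcommand{\M}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cB}{\mathcal B}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Sy}{\mathfrak S}
\newcommand{\Sl}{S_{\langle\lambda\rangle}(V_g)}

\title[Beyond the stable range]{Cohomology of the mapping class group with symplectic coefficients beyond the stable range}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Looijenga computed the cohomology of the genus $g$ mapping class group with values in the symplectic representation of a partition $\lambda$, in degrees up to about $2g/3-|\lambda|$. We compute it in degrees up to $(1-o(1))g-|\lambda|$, where it is no longer stable. In this range Looijenga's map is onto, and we give the dimension of its kernel. In degrees of the parity of $|\lambda|$ it is onto up to $g-1-|\lambda|$. We deduce this from a description of the rational cohomology of $\M_{g,n}$ up to degree $(1-o(1))g$, for all $n$: it is tautological, and Pixton's relations form a basis of the relations.
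\end{abstract}

\maketitle

\section{Introduction}

Let $\G^n_{g,r}$ be the mapping class group of a compact connected oriented surface of genus $g$ with $r$ boundary circles and $n$ numbered points. Indices equal to zero are dropped, and coefficients are rational unless others are shown. Let $V_g$ be the first homology of the closed surface. A partition $\lambda$ of $s\le g$ defines an irreducible representation $\Sl$ of its symplectic group. Looijenga \cite{L} constructed a graded vector space $B^\bullet_\lambda$, which lives in degrees of the parity of $s$, and a map
$$\phi:H^\bullet(\G_\infty)\otimes B^\bullet_\lambda\to H^\bullet(\G_g;\Sl).$$
He proved that $\phi$ is an isomorphism in degrees $\le N(g)-s$, where $N(g)$ is the range of Harer stability.

It is now known that $N(g)$ is $2g/3$ up to a bounded error (see \cite{W}), and that $H^\bullet(\G_\infty)=\Q[\kappa_1,\kappa_2,\dots]$ \cite{MW}. The dependence on $\lambda$ has also been improved. For $\G_{g,1}$, stabilization is onto in homological degrees below $\frac23(g-s)$ \cite{GKRW}, and below $\frac12g-\frac14\ell$ if $\lambda$ has $\ell$ parts \cite{MPPR}. These results concern degrees in which the cohomology does not depend on $g$. We go on to degrees in which it does.

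Call an integer $a\ge0$ \emph{admissible} if $a\not\equiv2\pmod 3$, and put $\Pi(q)=\prod(1-q^a)^{-1}$, the product over admissible $a>0$.

\begin{theorem}\label{main}
There are integers $M(g)\le g-1$, for $g\ge2$, with
$$M(g)\ge\lfloor(6g-2)/7\rfloor\qquad\text{and}\qquad\lim_{g\to\infty}M(g)/g=1,$$
such that the following holds for every partition $\lambda$ of $s$.
\begin{enumerate}
\item[(i)] If $k+s$ is even and $\le g-1$, then $\phi$ is onto in degree $k$.
\item[(ii)] If $k+s$ is odd and $<M(g)$, then $H^k(\G_g;\Sl)=0$.
\item[(iii)] If $k+s=2d\le M(g)$, then the dimension of the kernel of $\phi$ in degree $k$ is the coefficient of $q^{3d-g-1}$ in $\rho_\lambda(q)\Pi(q)/(1-q^2)$.
\end{enumerate}
\end{theorem}

The series $\rho_\lambda$ is defined as follows. Consider the partitions of the set $\{1,\dots,s\}$ with an admissible label $a_I$ on each part $I$, where $a_I\ne0,3$ if $|I|=1$ and $a_I\neq0$ if $|I|=2$. Give such an object the weight $\sum_I(a_I+3|I|-3)$. These objects span a graded permutation representation of $\Sy_s$, and $\rho_\lambda(q)$ is the graded multiplicity in it of the irreducible representation of the conjugate partition $\lambda'$. Keeping only labels divisible by $3$ gives back $B^\bullet_\lambda$, regraded.

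\smallskip
\emph{Example 1.} For $2d\le M(g)$ we get $H^{2d-1}(\G_g)=0$ and
$$\dim H^{2d}(\G_g)=p(d)-a(3d-g-1),$$
where $p$ counts partitions and $a$ counts partitions with no part among $5,8,11,\dots$. This is the formula that Faber and Zagier guessed for the tautological ring; see \cite{F,Be}.

\smallskip
\emph{Example 2.} For $\operatorname{Sym}^sV_g$ only singletons with distinct labels contribute. So in the range of (iii), $\phi$ is injective precisely when $3d-g-1$ is less than the sum of the first $s$ terms of $1,4,6,7,9,10,\dots$.

\begin{para}\label{pixton}
The theorem comes from a statement about the moduli space $\M_{g,n}$ of smooth pointed curves. A class is \emph{tautological} if it lies in the image of $\Q[\kappa_1,\kappa_2,\dots,\psi_1,\dots,\psi_n]$; for twisted coefficients this notion is studied in \cite{PTY}. We use the Arbarello--Cornalba classes $\kappa_j$, with $\kappa_0=2g-2+n$. Put
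$$A_k=\frac{(6k)!}{(3k)!(2k)!},\quad \Phi_0=\sum_k A_kT^k,\quad\Phi_1=\sum_k\frac{6k+1}{6k-1}A_kT^k,\quad\Phi_{a+3}=T\Phi_a.$$
Take a variable $\xi_a$ of weight $a$ for each admissible $a>0$, and set
$$\Psi=\Phi_0+\sum_a\xi_a\Phi_a,\qquad Z=\exp\Bigl(-\sum_{j\ge0}\kappa_j[\log\Psi]_{T^j}\Bigr).$$
\emph{Pixton's relations} \cite{P} in degree $2d$ are the coefficients of the monomials $\xi^\nu$ in the part of cohomological degree $2d$ of $Z\prod_i\Phi_{a_i}(\psi_i)$. Here $3d-g-1-\sum a_i$ minus the weight of $\xi^\nu$ must be even and nonnegative. They vanish in $H^{2d}(\M_{g,n})$ by \cite[Corollary 2]{PPZ}. For $n=0$ they are the Faber--Zagier relations.

We define $M(g)$ as the largest integer $\le g-1$ such that, for all $n$, the relations of degree $\le M(g)$ are linearly independent.
\end{para}

\begin{theorem}\label{moduli}
The number $M(g)$ satisfies the estimates of Theorem \ref{main}. Let $g\ge2$ and $n\ge0$. If $2d\le g-1$, then $H^{2d}(\M_{g,n})$ is tautological. If $2d\le M(g)$, then $H^{2d-1}(\M_{g,n})=0$, and Pixton's relations are a basis of the relations in degree $2d$.
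\end{theorem}

One would like $M(g)=g-1$. We do not prove this, and our proof that $M(g)/g\to1$ is not effective. Also, for $s$ close to $g$ or larger, our range does not contain that of \cite{MPPR}.

The starting point is the secondary stability theorem of Galatius, Kupers and Randal-Williams \cite{GKRW}. In Section 3 we find the effect of an extra boundary circle on the secondary stable groups, and we extend the range of secondary stability as far as we need. For this we use the stability Hopf algebra of Randal-Williams \cite{RW} and a relation modelled on Bar-Natan's neck cutting \cite{BN}. In Section 4 we compute the rational secondary stable groups, a problem posed in \cite{GKRW}, by comparing Looijenga's stratification with the Fourier transform of the Jacobian. This counts the relations. Their independence is an interpolation problem, solved in Section 5 with auxiliary determinants, in the manner of the algebraicity and holonomy criteria of \cite{Bo,CDT}.

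\section{Gluing operations}

\begin{para}\label{setup}
In Sections 2--4 a surface has an \emph{outer} boundary circle. Its other boundary circles are called \emph{holes} and are labelled by a finite set $J$. Put $C(J)=\bigoplus_gC_\bullet(\G_{g,1+|J|})$. This complex is bigraded by genus $g$ and degree $d$, and we call $d-g$ the \emph{excess}. Boundary connected sum $\natural$ along a fixed interval of the outer circle makes $R=C(\emptyset)$ an algebra and $C(J)$ a left $R$-module. Tensor products over $R$ are derived.

Let $\sigma\in H_0(\G_{1,1})$ be the class of a point and let $\tau\in H_2(\G_{3,1})$ be a generator; $\kappa_1$ is nonzero on $\tau$. We attach these classes along the two halves of the interval, so that they commute. Let $\bar R$ be the cone of $\sigma$ on $R$, and $Q$ the cone of $\tau$ on $\bar R$. Both are right $R$-modules. The complex $\bar C(J)=\bar R\otimes_RC(J)$ computes the homology of genus $g$ relative to genus $g-1$. We use the following results of \cite[Section 3, Theorems A and B]{GKRW}.
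\begin{enumerate}
\item[(G1)] $R$ is an $E_2$-algebra, and $\operatorname{Tor}^R(\Q,\Q)$ vanishes in negative excess.
\item[(G2)] $H_d(\G_{g,1},\G_{g-1,1};\Z)$ is zero if $3d<2g$ and is $\Z$ if $3d=2g$.
\item[(G3)] $H_{g,d}(Q)=0$ if $5d<4g$.
\end{enumerate}
Recall also that $H_1(\G_{2,1};\Z)=\Z/10$, generated by a nonseparating twist.

The \emph{secondary stable homology} is $\cH(J)=H(\bar C(J))[\tau^{-1}]$. We set $\tau=1$ in it and grade it by $\delta=3d-2g$. Write $\cH=\cH(\emptyset)$. By (G2) and (G3), $\cH_\delta$ is finite dimensional, it is zero for $\delta<0$, and $\cH_0=\Q$.

Attaching a cobordism to the boundary, away from the interval, gives a map of $R$-modules. Up to homotopy it depends only on the diffeomorphism type of the cobordism, and all identities between such maps below are instances of this. We need:
\begin{itemize}
\item $y_j$, the sum with an annulus, which creates a hole $j$;
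\item $\epsilon_j$, which caps the hole $j$;
\item $\beta_j$, which joins the hole $j$ to the outer circle by a band;
\item $m_{ij}$, which joins two holes by a band;
\item $\gamma_{ij}$, which glues two holes to each other.
\end{itemize}
The last three raise the genus by one. We have $\epsilon_jy_j=1$ and $\beta_jy_j=\sigma$. A class is \emph{reduced in} $I\subset J$ if $\epsilon_i$ kills it for all $i\in I$, and \emph{reduced} if $I=J$.
\end{para}

\begin{lemma}\label{product}
The class $\sigma$ acts as zero on $H(\bar C(J))$. There is a product
$$H(\bar C(J))\otimes H(\bar C(J'))\to H(\bar C(J\sqcup J'))$$
that commutes with gluing operations on either factor. It is the usual product if one factor comes from an absolute class. The same holds with coefficients in filtered complexes that are functorial for embeddings of surfaces.
\end{lemma}

\begin{proof}
Let $S$ be the sum of two surfaces, and attach the tori $T_1,T_2$ that stabilize them side by side. The cross product lands in the total cofibre of the square formed by $S$, $S\natural T_1$, $S\natural T_2$ and $S\natural T_1\natural T_2$. The half twist $c\in\G(T_1\natural T_2)$ centralizes $\G(S)$ and carries one torus to the other. So the map
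$$(S\natural T_2,S)\to(S\natural T_1\natural T_2,S\natural T_1),$$
which is $\sigma$, is chain homotopic to the boundary map followed by the product with the $1$-cycle $c$ \cite[Lemma 2.5]{W}. Fix a rational $2$-chain of $\G_{2,1}$ that bounds $c$. It gives a null-homotopy, and hence a retraction of the total cofibre onto $\bar C$. This is natural in $S$, as all choices are supported in $T_1\natural T_2$.

If one factor is absolute, the cross product comes from one of the two copies of $\bar C$ in the total cofibre. The retraction is the identity on one copy and conjugation by $c$ on the other.
\end{proof}

We never need this product to be associative.

\begin{lemma}
There is a reduced class $v\in H_{1,2}(\bar C(\{1,2\}))$ with $\beta_1\beta_2v=\tau$.
\end{lemma}

\begin{proof}
Let $t_0,t_1,t_2\in H_1(\G_{0,3};\Z)$ be the twists about the outer circle and the holes. In genus one there is a lantern formed by these three curves and four nonseparating ones. Hence $t_0-t_1-t_2$ is the boundary of some $v\in H_2(\G_{1,3},\G_{0,3};\Z)$. After applying $\beta_1\beta_2$ all three curves are nonseparating, so the boundary of $\beta_1\beta_2v$ generates $\Z/10$. By (G2), $\beta_1\beta_2v$ is rationally a nonzero multiple of $\tau$. Projecting $v$ to its reduced part does not change this image, because $\beta_jy_j=\sigma$ acts as zero. Now rescale.
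\end{proof}

Put $u=\beta_2v$. It is a reduced class with one hole, of genus $2$ and degree $2$, and $\beta u=\tau$.

\section{Holes and secondary stability}

\begin{para}\label{arcs}
Put $X(J)=H(\Q\otimes_RC(J))$. It receives a map from $H(\bar C(J))$. Filtering a right module $P$ by genus gives a spectral sequence
\begin{equation}\label{cells}
H(P)\otimes X(J)\Rightarrow H(P\otimes_RC(J)),
\end{equation}
whose differentials lower the genus of the second factor. By the same device and (G1), if a module has no homology in excess $<c$, then neither has its tensor product with $\Q$.

Through the maps $y_j$, the space $X(J)$ is the direct sum of the reduced parts of the $X(I)$, $I\subset J$. Write $X_r(g)$ for the reduced part of $X(J)$ in genus $g$ and excess zero, where $|J|=r$. Thus $X_0(0)=\Q$ and $X_0(g)=0$ for $g>0$.

Let $b_0$ be a point of the outer circle and $b_1$ another boundary point. Let $\cB$ be the complex of nonseparating systems of arcs from $b_0$ to $b_1$. It is $(2g-2)$-connected if $b_1$ is on the outer circle, and $(2g-1)$-connected otherwise. Its subcomplex of \emph{ordered} systems, whose anticlockwise order at $b_0$ is the clockwise order at $b_1$, is $(g-2)$-connected. See \cite{H} and \cite[Sections 2 and 4]{W}.

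Taking coefficients in the chains of such a complex gives an $R$-module filtered by skeleta. By Shapiro's lemma, each orbit type contributes the module $C(\cdot)$ of the cut surface. Consider $p+1$ arcs between different circles, or $p$ arcs on one circle. Let $h$ be the genus of a regular neighbourhood of the arcs and the circles they meet. The cut surface has $p-2h$ new holes and genus $g-p+h$. If we place the system in degree $p$, its contribution is therefore shifted in excess by $h$. We call the system \emph{planar} if $h=0$.
\end{para}

\begin{lemma}\label{words}
The space $X(J)$ vanishes in negative excess. Let $J=J'\sqcup\{j\}$. Then $X_{|J|}(g)$ has a filtration whose $p$th graded piece, $p\ge1$, is a quotient of the space of \emph{words of length $p$}: the classes of genus $g-p$ and excess zero in $X(J'\sqcup\{1,\dots,p\})$ that are reduced in $J'$. The following vanish in this quotient:
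\begin{enumerate}
\item[(a)] the words $xy_1\cdots y_p$, if $p\ne2$;
\item[(b)] the words $(\beta_1-m_{12}+m_{23}-\dots\pm\beta_{p+1})z$, where $z$ has excess one and is reduced in $J'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $b_1$ on the hole $j$. The cone of the augmentation of the module given by $\cB$ has no homology in excess $\le0$. So after tensoring with $\Q$, that module maps onto $X(J)$ in excess $\le0$. Its term $p=0$ has fewer holes and its other terms have lower genus. The first assertion follows by induction on $g$ and then on $|J|$.

Now shrink the hole $j$ to a marked point. By the Gysin sequence this does not change $X(J)$ in excess zero. The complex $\cB$ maps to the complex $\cB'$ of nonseparating systems from $b_0$ to the point, so we still get a surjection if we use $\cB'$. Only planar systems contribute in excess zero, and in $\cB'$ these form one orbit for each $p$. The new holes lie between consecutive arcs. Deleting an arc joins the two adjacent circles by a band. The term $p=0$ gives the image of $y_j$. This proves the description and (b).

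For (a) with $p=1$, take the nonplanar system of three arcs. Each of its three faces induces $y_1$, and so does their alternating sum. For $p\ge3$, add to a planar system an arc that leaves $b_0$ before the first arc and arrives between the second and the third. Deleting it induces $y_2$. Deleting any other arc leaves a nonplanar system, which contributes nothing in excess zero.
\end{proof}

A word is a sum of words that are reduced at some of the positions $1,\dots,p$ and carry the letter $y$ at the others. Those with $i$ reduced positions form copies of $X_{|J'|+i}(g-p)$.

\begin{lemma}\label{low}
\begin{enumerate}
\item[(a)] $X_r(g)=0$ for $g<2r$.
\item[(b)] $X_1(2)$ is spanned by $u$, and $X_2(4)$ by $u\cdot u$.
\item[(c)] Let $x\in H(\bar C(J'))$ be reduced of excess zero. A word made of $x\cdot u$ and letters $y$ is equivalent to a word with only letters $y$.
\item[(d)] $X_r(g)=0$ if $r\le2$ and $2r<g<2r+4$.
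\end{enumerate}
\end{lemma}

\begin{proof}
By induction on $g$, a word with a reduced position needs $g\ge2r+1$, and a word $xy_1y_2$ needs $g\ge2r$. This proves (a). It also shows that $X_r(2r)$ is spanned by the words $xy_1y_2$ with $x\in X_{r-1}(2r-2)$.

In genus $\le2$, $H(\bar R)$ has no negative excess. So by \eqref{cells} the reduced part of $H_{2,2}(\bar C(\{j\}))$ injects into $X_1(2)$, and both are spanned by $u$. Lift $u$ to homology with coefficients in $\cB$ and pass to $\cB'$. Being of degree $2$, the lift lies in the $2$-skeleton. Its leading term has degree zero, hence genus zero, and so is a multiple of $y_1y_2$. This multiple is nonzero since $u\ne0$ in $X_1(2)$. By Lemma \ref{product} the leading term of $u\cdot u$ is a nonzero multiple of $uy_1y_2$. This proves (b).

The classes $\beta_1v$, $m_{12}v$ and $\beta_2v$ all have image $\tau$ under $\beta$. So each equals $u$ modulo the image of $y$. Apply Lemma \ref{words}(b) to $x\cdot v$, with $v$ in two adjacent positions and $y$ elsewhere. Three consecutive terms give the word in (c), up to words with only letters $y$, and their signs alternate. The other terms are multiples of $\sigma$. This proves (c).

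We prove (d) by induction on $g$. Words with two or more reduced positions need $g\ge2r+4$. Words with one come from $X_r(2r)$ and are removed by (b) and (c). What remains is $X_{r-1}(g-2)$, which is zero.
\end{proof}

\begin{proposition}\label{hole}
The map $(\epsilon_j,\beta_j):\cH_\delta(J\sqcup\{j\})\to\cH_\delta(J)\oplus\cH_{\delta-2}(J)$ is an isomorphism.
\end{proposition}

\begin{proof}
A right inverse is $(a,b)\mapsto ay_j+b\cdot u$. For injectivity, let $u_i$ be a copy of $u$ with hole $i$ and consider the operator $U(x)=m_{ji}(x\cdot u_i)$ on $\cH(J\sqcup\{j\})$.

We claim that $U$ is invertible. After inverting $\tau$, we may compute $\cH(J\sqcup\{j\})$ with coefficients in the complex of ordered arcs from the outer circle to the hole $j$. The operator $U$ preserves the skeletal filtration. In each cut surface the hole $j$ has become part of the outer circle. So on the graded pieces $U$ is $x\mapsto\beta_i(x\cdot u_i)=\tau x$, and the claim follows.

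Split the hole of $u$ into holes $i,i'$ by attaching a pair of pants. Capping either of them gives back $u$. By \eqref{cells} and Lemma \ref{low}(a), the reduced part of $\cH(\{i,i'\})$ vanishes for $\delta\le2$. So the split class is $u_iy_{i'}+y_iu_{i'}$. Since $m_{ji}$ is this splitting followed by $\gamma_{ji}$, and $\gamma_{ji}y_i=\beta_j$, we get
$$U(x)=\gamma_{ji}(x\cdot u_i)\,y+\beta_j(x)\cdot u.$$
Also $U(ay)=ay$. Hence if $\beta_jx=0$, then $x$ is in the image of $y_j$. If moreover $\epsilon_jx=0$, then $x=0$.
\end{proof}

\begin{proposition}\label{heart}
$X_r(g)=0$ unless $(r,g)$ is $(0,0)$ or $(1,2)$.
\end{proposition}

\begin{proof}
By Proposition \ref{hole} we have $u\cdot u=v$ in $\cH_4(\{1,2\})$. Use the reduced part of \eqref{cells} with $P=\bar R[\tau^{-1}]$. As $v$ has genus one, the leading term $1\otimes(u\cdot u)$ must be killed by differentials. Their sources have $\delta=7$ and a second factor of genus $>4$. That factor then lies in $X_2(g)$ with $5\le g\le7$, which is zero. So $X_2(4)=0$.

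Now induct on $g$ in Lemma \ref{words}. For $r\ge2$, words with a reduced position vanish, and $xy_1y_2$ can only contribute to $X_2(4)$. For $r=1$, words with a reduced position are removed by Lemma \ref{low}(c), which leaves $y_1y_2$.
\end{proof}

\begin{proposition}\label{slope}
$H(Q)$ vanishes in negative excess.
\end{proposition}

\begin{proof}
By (G1), $L=\operatorname{Tor}^R(\Q,\Q)$ is a connected Hopf algebra, and its part $\Delta$ of excess zero is a Hopf subalgebra \cite{RW}. We first bound $\Delta$.

Take no holes and put $b_1$ on the outer circle. The augmented chains of $\cB$ give a module that is $\Q$ in genus zero and otherwise has homology only in positive excess. So $\Delta$ is spanned by the contributions of planar systems. These consist of $p$ parallel arcs, which cut off holes $1,\dots,p$ in a row. By Proposition \ref{heart} the contributions are words in $y$ with at most one letter $u$.

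For $i\ge2$, add an arc that leaves $b_0$ next to the fixed interval and arrives at $b_1$ in the hole $i$. Deleting it induces $y_i$, and deleting any other arc leaves a nonplanar system. So only the words $\emptyset$, $y$, $u$ and $yu$ remain. Thus $\Delta$ lives in genus $0,1,3,4$, with dimension at most one in each.

Suppose that a right module $P$ has a map to $\Q$ that identifies $\operatorname{Tor}^R(P,\Q)$ with $\Delta$. Then $H(P)$ has no negative excess. Indeed, the Eilenberg--Moore spectral sequence for $H(P)$ begins with $\operatorname{Cotor}_L(\Delta,\Q)$. By \cite[Section 4]{MM} this is $\operatorname{Cotor}_{L'}(\Q,\Q)$ for the coalgebra $L'=\Q\otimes_\Delta L$. The augmentation ideal of $L'$ has positive excess, so its cobar complex has no negative excess.

The algebra $\Delta$ is free over the exterior algebra on the class $[\sigma]$, so its dimension is $2$ or $4$. If it were $2$, we could take $P=\bar R$, contradicting $H_{3,2}(\bar R)\ne0$. So it is $4$. By (G3), the kernel of $Q\to\Q$ has no homology of negative excess in genus $\le4$. Hence the four-dimensional space $\operatorname{Tor}^R(Q,\Q)$ maps onto $\Delta$, and we can take $P=Q$.
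\end{proof}

\section{The secondary stable homology}

\begin{theorem}\label{secondary}
$\cH$ lives in even degrees, and $\sum_n\dim\cH_{2n}\,q^n=\Pi(q)$.
\end{theorem}

For a surface $S$ without holes put $V=H_1(S)$. Define $\cH(\wedge^s)$ like $\cH$, with coefficients in $\wedge^sV$, and grade it by $\delta=3d-2g+s$. We compute it for large $s$ in two ways.

\begin{para}\label{strata}
The first way follows \cite[Section 2]{L}. Consider the Borel construction of the diffeomorphism group of $S$ acting on $S^s$. Moving one of the $s$ points to a fixed place in a collar gives an idempotent. The common kernel of these idempotents is the homology with coefficients in $V^{\otimes s}$, shifted by $s$. Its $\Sy_s$-invariant part corresponds to $\wedge^sV$.

Filter $S^s$ by the open sets where at least $s-c$ of the points are distinct. The graded pieces are Thom spaces of sums of tangent lines over the spaces $B\G^P_{g,1}$, where $P$ is a partition of $\{1,\dots,s\}$. Refine this filtration by the skeleta of $(\mathbb{CP}^\infty)^P$, which classifies the tangent lines. Each graded piece is now a sum of evenly shifted copies of complexes $C(P)$.

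Apply Proposition \ref{hole}. A part of size $m$, with a $2j$-cell and the class $y$ or $u$, contributes a generator that we call $z_{j,2m}$ or $z_{j,2m+1}$ respectively. The idempotents preserve the filtration and project onto the singletons labelled $z_{0,2}$. So we get a spectral sequence
\begin{equation}\label{ss}
E^1=\cH\otimes\Q[z_{j,i}:j\ge0,\ i\ge2,\ (j,i)\ne(0,2)]\ \Rightarrow\ \bigoplus_s\cH(\wedge^s),
\end{equation}
in which $z_{j,i}$ has $s=\lfloor i/2\rfloor$ and $\delta=6j+2i-6$. It is multiplicative by Lemma \ref{product}. Since $\epsilon$ and $\beta$ commute with products, the product on $E^1$ of a class of $\cH$ and some generators is the evident one, for any bracketing.
\end{para}

\begin{para}\label{fourier}
For the second way, consider the graded commutative ring
$$A=\bigoplus_{g,d,s}H_d(\G_{g,1};\wedge^sV).$$
By \cite{K} and \cite{MW}, the stable cohomology with coefficients in $\wedge^\bullet V$ is the polynomial algebra on the twisted Morita--Mumford classes
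$$\kappa_{j,i}\in H^{2j+i-2}(\G_{g,1};\wedge^iV),\qquad j+i\ge2.$$
These are primitive for $\natural$. Hence $A[\sigma^{-1}]=\Q[\sigma^{\pm1},t_{j,i}]$, with $t_{j,i}$ dual to $\kappa_{j,i}$.

We also use the contraction formula of Kawazumi and Morita \cite{KM}; see \cite{KRW}. Draw $\kappa_{j,i}$ as a vertex with label $j$ and $i$ legs. Contracting classes of positive degree along the edges of a connected graph gives $\pm\kappa_{j',i'}$. Here $i'$ is the number of free legs, and $j'$ is the sum of the labels plus the first Betti number.

On the exterior algebra of one handle, let $*$ send $1$ to the symplectic class $\omega$, send $\omega$ to $-1$, and fix the vectors. The tensor product over all handles is the Fourier transform $\wedge^sV\cong\wedge^{2g-s}V$, which commutes with the symplectic group. So $*$ is a ring automorphism of $A$. Up to sign it exchanges $\sigma$ and $\omega\in H_0(\G_{1,1};\wedge^2V)$, and $\omega$ is a nonzero multiple of $\sigma t_{0,2}$. In particular $\sigma$ is not a zero divisor in $A[\omega^{-1}]$.

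For degree reasons $*\tau\equiv c\,\sigma^3t_{0,3}^2$ modulo $t_{0,2}$. We have $c\ne0$: the complete contraction of $\kappa_{0,3}^2$ is proportional to a sum of $15$ terms $\pm\kappa_1$, one for each matching of six legs, and $15$ is odd. Therefore $*$ gives an isomorphism
\begin{equation}\label{N}
A[\omega^{-1},\tau^{-1}]/(\sigma)\cong\Q[\sigma^{\pm1},t_{0,3}^{\pm1}][t_{j,i}:j+i\ge2,\ (j,i)\ne(0,2),(0,3)].
\end{equation}

Let $N_\delta$ be the colimit of the $\cH_\delta(\wedge^s)$, $s$ even, under multiplication by $\omega$. By \eqref{N}, $N$ is the polynomial algebra on the noninvertible $t_{j,i}$. In the grading of the left side, $t_{j,i}$ has $\delta=6j+2i-6$. The generators with $i\ge2$ match the $z_{j,i}$ other than $z_{0,3}$. Those with $i\le1$ have $\delta/2=1,3,4,6,\dots$.
\end{para}

\begin{lemma}\label{image}
The image of $\cH_{2n}$ in $N$ has dimension at most the coefficient of $q^n$ in $\Pi(q)$.
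\end{lemma}

\begin{proof}
Let $t_{j,i}$ be a noninvertible generator with $i=2m+e\ge2$, where $e\in\{0,1\}$. Let an alternating tensor with $m+e$ legs act on $\wedge^\bullet V$ by contraction with $m$ legs, followed by exterior multiplication with the remaining leg if there is one. Let $D_{j,i}$ be the resulting cap product with $\kappa_{j,m+e}$.

By primitivity $D_{j,i}$ is a derivation of $A$. It also acts on the relative homology, compatibly with the $A$-module structure. It kills all classes with $s=0$, and $D_{j,i}\omega\in\Q\sigma$. So it induces a derivation of \eqref{N} that kills the image of $\cH$.

Evaluate $D_{j,i}t_{j',i'}$ at the point where $\sigma=t_{0,3}=1$ and the other generators vanish. Evaluation there is the pairing with $\exp\kappa_{0,3}$, and $*$ exchanges contraction and multiplication. So the value is the coefficient of $\kappa_{j',i'}$ in a sum of connected graphs. In each of them $m$ legs of $\kappa_{j,m+e}$ are joined to copies of $\kappa_{0,3}$ or to the remaining leg. Graphs with a cycle give $j'>j$. The only tree has $m$ copies of $\kappa_{0,3}$. Its occurrences all contribute equally, by symmetry, and give a nonzero multiple of $\kappa_{j,i}$.

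So the constant terms of the vector fields $D_{j,i}$ are linearly independent. They kill the lowest-order part of any element of the image of $\cH$. That part thus lies in a polynomial algebra with the same generator degrees as the $t_{j,i}$ with $i\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{secondary}]
By \eqref{ss}, $\cH_0(\wedge^2)$ is spanned by $z_{0,3}^2$. By \eqref{N}, $\omega$ is nonzero in it. So the colimit of \eqref{ss} is a spectral sequence converging to $N$, with $E^1=\cH\otimes\Q[z]$, where $z$ now stands for the generators of positive degree.

Suppose that some generator is not a permanent cycle, and take one of least degree $\delta$. Lift the monomials in the generators of lower degree to $N$. Then $N_\delta$ is spanned by the products of these lifts with the image of $\cH$, together with lifts of a proper subspace of the span of the generators of degree $\delta$. By Lemma \ref{image}, $\dim N_\delta$ is then smaller than \eqref{N} allows. So all generators are permanent cycles, the sequence degenerates, and $\cH\otimes\Q[z]\cong N$.
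\end{proof}

\begin{corollary}\label{relative}
Let $k\le g-1$. Then $H_k(\G^n_{g,1},\G^n_{g-1,1})$ is zero for odd $k$. For $k=2d$ its dimension is the coefficient of $q^{3d-g}$ in $\Pi(q)\bigl(\frac{1+q}{1-q^3}\bigr)^n$.
\end{corollary}

\begin{proof}
Filter by the skeleta of $(\mathbb{CP}^\infty)^n$. By \eqref{cells}, Lemma \ref{words} and Proposition \ref{slope}, the cone of $\tau$ on the relative chains has no homology in negative excess. So for $k\le g-1$ the group does not change when $\tau$ is inverted. After inverting $\tau$, the spectral sequence of the filtration lives in even degrees, by Proposition \ref{hole} and Theorem \ref{secondary}. It therefore degenerates and gives the formula.
\end{proof}

\section{An interpolation theorem}

This section is independent of the preceding ones. Put $w_i=\lfloor3i/2\rfloor$, so that $w_0,w_1,\dots$ are the admissible integers, and
$$\pi_i=\frac{2w_i-1}6,\qquad D_i(k)=\prod_{l=1}^i(k-\pi_l),\qquad r_i(k)=\frac{k(k-1)\cdots(k-i+1)}{D_i(k)}.$$
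Then $r_0,\dots,r_i$ is a basis of the rational functions that are bounded at infinity and have only simple poles, all among $\pi_1,\dots,\pi_i$.

Let $\cO=\Q[[x_1,x_2,\dots]]$, with $x_i$ of weight $w_i$, and let $I_n$ be the ideal of series of weight $\ge n$. Put $x_0=1$ and $Y_k=\sum_{i\le k}r_i(k)x_i$. Give $Y_k$ the \emph{degree} $k$. Let $P_d\subset\cO$ be the space of homogeneous polynomials of degree $d$ in $Y_1,Y_2,\dots$.

\begin{theorem}\label{interp}
For every $\alpha>1$ there is a $c$ such that $P_d\to\cO/I_{N+1}$ is onto whenever $d\ge\alpha N+c$. For $\alpha=3/2$ one can take $c=2$.
\end{theorem}

\begin{lemma}\label{sections}
\begin{enumerate}
\item[(a)] There is a $G_i\in P_{2i}$ that is $x_i$ times a unit modulo $(x_{i+1},x_{i+2},\dots)$.
\item[(b)] If $i\le m$, then $(1+x_1+\dots+x_m)^2x_i^a$ is congruent modulo $(x_{m+1},x_{m+2},\dots)$ to an element of $P_{2m+ia}$.
\end{enumerate}
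\end{lemma}

\begin{proof}
Modulo $(x_{m+1},\dots)$, the expression $D_m(k)Y_k$ is a polynomial in $k$ of degree $m$, with leading coefficient $\ell=1+x_1+\dots+x_m$. Hence the finite difference
$$G_i=\sum_j(-1)^j\binom{2i}jD_{i-1}(j)D_{i-1}(2i-j)Y_jY_{2i-j}$$
vanishes modulo $(x_i,x_{i+1},\dots)$. Put $E(k)=k(k-1)\cdots(k-i+1)D_{i-1}(2i-k)$, which has degree $2i-1$. The coefficient of $x_i$ in $G_i$ is
$$2\sum_j(-1)^j\binom{2i}j\frac{E(j)}{j-\pi_i}=\frac{2\,(2i)!\,E(\pi_i)}{\prod_{j=0}^{2i}(j-\pi_i)}\ne0.$$
This proves (a). In the same way, for $e\ge2m$ the element
$$\sum_j(-1)^j\binom{2m}jD_m(j)D_m(e-j)Y_jY_{e-j}$$
of $P_e$ is congruent to $\pm(2m)!\,\ell^2$. As $x_i$ is a linear combination of $1,Y_1,\dots,Y_i$, we get (b).
\end{proof}

This already gives the case $\alpha=3/2$. Order the monomials lexicographically, comparing the variables of largest index first. Multiplying the $G_i$ with the elements of (b) for $m=1$ and with powers of $Y_1$, we see that $\prod x_i^{a_i}$ is the least monomial of an element of $P_d$ once $d\ge2+a_1+\sum_{i\ge2}2ia_i$. It remains to note that $2i\le\frac32w_i$ for $i\ge2$.

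\begin{para}\label{curves}
\emph{Reduction to curves.} Put $\theta_k=Y_k/Y_1^k$. The functions $k,r_1(k),\dots,r_i(k)$ are independent on $\{1,\dots,i+1\}$, since a combination of them has a numerator of degree $\le i+1$ that vanishes at $0$. So $\theta_2-1,\dots,\theta_{i+1}-1$ are coordinates modulo $(x_{i+1},\dots)$. Subtracting from $\theta_{i+1}$ a power series in $\theta_2-1,\dots,\theta_i-1$, we get an element $z_i\in(x_i,x_{i+1},\dots)$. It is a nonzero multiple of $x_i$ plus terms of greater weight. Thus the $z_i$ are coordinates that define the same weights.

It suffices to find one $k\ge2$ and one $c$ such that, for all $N$, the polynomials in $\theta_2,\dots,\theta_k$ of weighted degree $\le\alpha N+c$ span $\Q[[z_1,\dots,z_{k-1}]]$ modulo $I_{N+1}$. This property passes from $k$ to $k+1$, because $p\,\theta_{k+1}^a$ is $p\,z_k^a$ plus lower powers of $z_k$, and $k+1\le w_k$.

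Now $z_1,\dots,z_{k-1}$ are formal coordinates on the weighted projective space $\mathbb P(1,\dots,k)$ at the point $o=(1:\dots:1)$. For a branch $b$ at $o$ of an irreducible curve $C$, put $e_b=\min_i\operatorname{ord}_b(z_i)/w_i$, and let $e(C)=\sum_be_b$. Take $\alpha$ rational and fix $t$ with $1<t<\alpha$.

Suppose that $e(C)\le t\deg C$ for all $C$. Blow up the ideal $I$ of functions of weight $\ge m$ at $o$, where $m$ is a common multiple of $w_1,\dots,w_{k-1}$. Let $E$ be the exceptional divisor and $H$ the class of $\cO(1)$. Then $tmH-E$ is nef, so $\alpha mH-E$ is ample. By Serre vanishing, $H^1(I^a\otimes\cO(\alpha ma))=0$ for all large $a$ in an arithmetic progression; compare \cite[Section 5.4]{La}. This gives the required property.

So we assume from now on that for every $k\ge2$ there is a curve $C_k\subset\mathbb P(1,\dots,k)$ with $e(C_k)>t\deg C_k$, and we derive a contradiction.

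Note that $Y_2-Y_1^2$ does not vanish on $C_k$. Otherwise the least $i$ with $\theta_{i+1}\ne1$ on $C_k$ is at least $2$. Then $z_i=\theta_{i+1}-1$ on $C_k$, and B\'ezout's theorem gives $w_ie(C_k)\le(i+1)\deg C_k$, which is false.
\end{para}

\begin{para}\label{limit}
\emph{A limit point.} Fix a nonprincipal ultrafilter on the integers $k$. Let $\fp\subset\Q[Y_1,Y_2,\dots]$ be the homogeneous ideal of polynomials that vanish on almost all $C_k$. Then $Y_2-Y_1^2\notin\fp$. By B\'ezout's theorem,
\begin{equation}\label{star}
\text{if }p\in P_d\cap(I_n+\fp\cO)\text{ and }tn>d,\text{ then }p\in\fp.
\end{equation}

We construct a complete algebraically closed field $\Omega$, with a real valuation $v$ that is trivial on $\overline\Q$, and a point $\bar x\in\Omega^{\mathbb N}$ with $v(\bar x_i)\ge w_i$, such that \emph{a homogeneous polynomial vanishes at $\bar x$ if and only if it lies in $\fp$}.

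Enumerate the homogeneous polynomials over $\Q$ as $p_1,p_2,\dots$. If $p_j$ is defined and nonzero on $C_k$, then $\sum_b\operatorname{ord}_bp_j\le e(C_k)\deg p_j$. So the branches with $\operatorname{ord}_bp_j>2^je_b\deg p_j$ contribute less than $2^{-j}e(C_k)$ to $e(C_k)$. Choose a branch of $C_k$ for which this happens for no such $j$. Normalize its valuation so that $e_b=1$, and put $z_i=0$ on it for $i\ge k$. In the ultraproduct of the resulting Laurent series fields, take the elements whose valuation is bounded below, modulo those of infinite valuation. The completed algebraic closure of this field is $\Omega$, and the chosen branches define $\bar x$.
\end{para}

\begin{lemma}\label{det}
Let $h_1,\dots,h_n$ be power series in a variable $F$, where the coefficient of $F^k$ in $h_a$ lies in $P_{k-d_a}$. Let $b_l\in\Q[[F]]$ have order $l$, for $l\ge0$. Suppose that $h_a=\sum_lc_{al}b_l$, with $c_{al}$ of weight $\ge\mu l-\gamma_a$ for some $\mu\ge1$. If the series $h_a(\bar x)$ are linearly independent over $\Omega$, then
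$$(t\mu-1)\binom n2\le\sum_a(t\gamma_a-d_a).$$
\end{lemma}

\begin{proof}
Let $k_1<\dots<k_n$ be the lexicographically first exponents for which the minor of the coefficients of the $h_a$ is not in $\fp$. This minor has degree $\sum k_j-\sum d_a$. The change of basis is triangular and the earlier minors lie in $\fp$. So modulo $\fp\cO$ the minor is a multiple of $\det(c_{ak_j})$, which has weight $\ge\mu\sum k_j-\sum\gamma_a$. Now use \eqref{star} and $\sum k_j\ge\binom n2$.
\end{proof}

\begin{para}\label{borel}
\emph{The Borel transform.} With rising factorials, put
$$f=\sum_kY_k\,\frac{(1/6)_k(5/6)_k}{k!\,(3/2)_k}\,F^{k+1/2}=\sum_ix_i\sqrt F\,b_i,$$
where $b_i\in\Q[[F]]$ has order $i$. Let $f_0=f$ and $f_{j+1}=\int_0f_j\,dF$. Substitute $F=\sin^2(3\varphi/2)$. Gauss's formula gives
$$\sin j\varphi=\tfrac{2j}3\sqrt F\;{}_2F_1\bigl(\tfrac12+\tfrac j3,\tfrac12-\tfrac j3;\tfrac32;F\bigr).$$
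For $j=w_i+1$, the quotient of $(\frac12+\frac j3)_k(\frac12-\frac j3)_k$ by $(\frac16)_k(\frac56)_k$ is a combination of $r_0(k),\dots,r_i(k)$. So $\sqrt F b_0,\dots,\sqrt Fb_i$ have the same span as the $\sin j\varphi$ with $3\nmid j$ and $j\le w_i+1$. In particular
\begin{equation}\label{sine}
f=\sum_{3\nmid j}c_j\sin j\varphi,\qquad c_j\in I_{j-1}.
\end{equation}
Multiplication by $F$ and integration preserve series of this kind, and raise $j$ by at most $3$.
\end{para}

\begin{lemma}\label{algebraic}
At $\bar x$, the series $f_0,f_1,f_2,f_3$ are linearly dependent over $\Omega(F)$. All the $f_j$ and all the integrals $\int_0F^af^{2b}\,dF$ are algebraic over $\Omega(F)$.
\end{lemma}

\begin{proof}
Suppose the first assertion fails. Apply Lemma \ref{det} to the $4m$ series $F^{i-1/2}f_j$ with $i<m$ and $j<4$, and to the $b_l$ of \ref{borel}. We can take $\mu=3/2$, $d_a=i+j$ and $\gamma_a=3(i+j)+1$. This gives
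$$8\bigl(\tfrac32t-1\bigr)m^2\le2(3t-1)m^2+O(m).$$
Letting $m\to\infty$ we get $t\le1$, a contradiction.

Let $h$ be $f_j^2$ or one of the integrals. By \eqref{sine}, $h=\sum_lc'_l\cos l\varphi$ with $c'_l$ of weight $\ge l-O(1)$. Suppose that $h$ is transcendental. Apply Lemma \ref{det} to the $m^2$ series $F^ih^{i'}$ with $i,i'<m$, and to $b_l=(1-\cos\varphi)^l$. We can take $\mu=1$, $d_a\ge0$ and $\gamma_a=O(m)$. This gives $(t-1)m^4=O(m^3)$, again a contradiction.
\end{proof}

\begin{proof}[Completion of the proof of Theorem \ref{interp}]
We evaluate everything at $\bar x$. Let $G$ be the Galois group of the normal closure of $f$ over $\Omega(F)$. An algebraic primitive of an element of this normal closure lies in it, so it contains all $f_j$. Let $W_j$ be the $\Omega$-span of the conjugates of $f_j$, and put $W=W_0$.

By \eqref{sine}, the $f_j$ are Laurent series in $\zeta=e^{\sqrt{-1}\varphi}$ that converge on $|\zeta|=1$. The ring of such series is a domain and embeds in the Taylor series at $\zeta=1$. The group $\Sy_3$, generated by $\varphi\mapsto-\varphi$ and $\varphi\mapsto\varphi+2\pi/3$, acts on it and fixes $F$. Its action on the $f_j$ and their translates is therefore induced by elements of $G$. By \eqref{sine}, $f$ is odd and its three rotations add up to zero. So these rotations span a plane in $W$ on which $\Sy_3$ acts irreducibly.

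Since $f_j$ is odd, $W_j$ has no invariants and so contains no nonzero constants. Differentiation thus gives isomorphisms $W_{j+1}\cong W_j$. By Lemma \ref{algebraic}, $f_3$ satisfies a linear differential equation of order $\le3$. Hence $\dim W\le3$.

\emph{Step 1: $F$ has only one pole in the field $\Omega(F,f^2)$.} Otherwise the normalization of $\Omega[F,f^2]$ carries a regular differential with a nonzero residue at a pole of $F$. Subtract an exact form, so that it vanishes to high order at the zeros of $dF$ and of the conductor. It then has the form $p(F,f^2)\,dF$ with $p$ a polynomial. Its integral is not algebraic, against Lemma \ref{algebraic}.

\emph{Step 2: $\dim W=2$.} Let $c$ generate an inertia group at $F=\infty$. By Step 1, the abelian group $\pm\langle c\rangle\subset GL(W)$ is transitive on the conjugates of $f$. Consider any triple of conjugates with sum zero, and write it as $(h,ah,a'h)$ with $a,a'\in\pm\langle c\rangle$. Then $1+a+a'=0$ on $W$. As the eigenvalues are roots of unity, those of $a$ are primitive cube roots of unity and $a'=a^2$.

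The group $\pm\langle c\rangle$ has only one subgroup of order $3$. So the triples are the orbits of a single element $a$, and $\pm\langle c\rangle$ permutes them transitively. The span of each is therefore a plane that meets both eigenspaces of $a$. If $\dim W=3$, one eigenspace is a line, and it is the intersection of all these planes. This line is stable under $G$, since $G$ permutes the triples. That contradicts the irreducibility under $\Sy_3$.

\emph{Step 3: the only finite branch points of $f$ are $0$ and $1$.} Both are branch points, because $f$ is odd at $\zeta=\pm1$. Over an unbranched finite point no conjugate of any $f_j$ has a pole, for otherwise repeated integration would produce a logarithm.

The Wronskian of a basis of $W_j$ is nonzero, and $G$ acts on it by a character. So it has a rational order at each point of the projective line, and these orders add up to zero. The order is $\ge0$ at unbranched finite points and $\ge-2j-O(1)$ at infinity. At a finite branch point, $W$ contains an inertia eigenvector with nontrivial eigenvalue, and the order of its preimage in $W_j$ is larger by $j$. So there the Wronskian has order $\ge j-O(1)$. Letting $j\to\infty$, we see that there are at most two such points.

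\emph{Step 4.} A cover branched only over $0,1,\infty$ is defined over $\overline\Q$, and $f$ is regular away from these points. So $f$ is a finite $\Omega$-linear combination of functions defined over $\overline\Q$. Its coefficients, and hence the $\bar x_i$, span a finite-dimensional $\overline\Q$-vector space. On such a space $v$ takes finitely many values. As $v(\bar x_i)\ge w_i$, there is an $m$ with $\bar x_i=0$ for all $i>m$.

By Lemma \ref{sections}(a) and \ref{limit}, $G_i\in\fp$ for $i>m$. By descending induction on $i$ it follows that $x_i\in I_n+\fp\cO$ for all $n$ and all $i>m$. For $i\le m$, the polynomial of Lemma \ref{sections}(b) therefore lies in $P_{2m+ia}\cap(I_{ia}+\fp\cO)$. By \eqref{star} it lies in $\fp$ for large $a$, which gives $\bar x_i=0$. So $\bar x=0$, and then $Y_2-Y_1^2\in\fp$. This is the contradiction we sought.
\end{proof}

\section{Proofs of the main theorems}

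\begin{proposition}\label{indep}
Let $\alpha$ and $c$ be as in Theorem \ref{interp}, and put $N=3d-g-1$. If $d\ge\alpha N+c$, then Pixton's relations of degree $2d$ are linearly independent, for every $n$.
\end{proposition}

\begin{proof}
We have $A_k/A_{k-1}=12(6k-1)(6k-5)/k$. Hence the coefficient of $T^k$ in $\Phi_{w_i}$, divided by $A_k$, is a combination of $r_0(k),\dots,r_i(k)$ with a pole at $\pi_i$. So $\Phi_{w_0},\dots,\Phi_{w_i}$ have the same span as the series $\Phi'_l=\sum_kA_kr_l(k)T^k$ with $l\le i$. Note that $\Phi'_l$ has order $l$. Since
$$\frac\Psi{\Psi(0)}=\Phi_0+\sum_a\frac{\xi_a}{\Psi(0)}\bigl(\Phi_a-\Phi_a(0)\Phi_0\bigr),$$
there is an isomorphism $\Q[[\xi]]\cong\cO$ that preserves the weight filtration and turns $\Psi/\Psi(0)$ into $\sum A_kY_kT^k$. The coefficients of the $\kappa$-monomials of degree $2d'$ in $Z$ then span a unit times $P_{d'}$.

A linear dependence among the relations says that
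$$\sum_{i_1,\dots,i_n}L_{i_1\dots i_n}(Z)\prod_l\Phi'_{i_l}(\psi_l)$$
vanishes in degree $2d$. Here the $L_{i_1\dots i_n}$ are linear forms on $\cO$, not all zero, that vanish in weight $>N-\sum w_{i_l}$. Take a nonzero one with $\sum i_l$ minimal. The coefficient of $\prod\psi_l^{i_l}$ shows that it vanishes on a unit times $P_{d-\sum i_l}$. As $i_l\le w_{i_l}$, this contradicts Theorem \ref{interp}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{moduli}]
The condition of Proposition \ref{indep} reads
$$2d\le\frac{2\alpha(g+1)-2c}{3\alpha-1}.$$
Taking $\alpha=3/2$, and letting $\alpha\to1$, gives the two estimates for $M(g)$.

Let $n\ge1$. The classes $\kappa_j$ and $\psi_i$ define a map from $B\G^n_g$ to $\prod_jK(\Q,2j)\times(\mathbb{CP}^\infty)^n$. Let $K^\bullet$ be its relative cohomology, so that we have an exact sequence
\begin{equation}\label{les}
0\to H^{2d-1}(\M_{g,n})\to K^{2d}\to\Q[\kappa,\psi]^{2d}\to H^{2d}(\M_{g,n})\to K^{2d+1}\to0.
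\end{equation}
Pass to the circle bundles of $\psi_n$. By \cite[(2.1)]{L} and \cite{MW}, their relative cohomology is $H^\bullet(\G^{n-1}_{\infty,1},\G^{n-1}_{g,1})$. Filter it by genus and apply Corollary \ref{relative}. In degrees $\le g$ its odd part vanishes, and its dimension in degree $2d$ is the coefficient of $q^{3d-g-1}$ in $\frac{\Pi(q)}{1-q}\bigl(\frac{1+q}{1-q^3}\bigr)^{n-1}$.

The Gysin sequence now shows that $K^k=0$ for odd $k\le g$. It also shows that, for $2d\le g$, the dimension of $K^{2d}$ is the coefficient of $q^{3d-g-1}$ in
$$\frac{\Pi(q)}{(1-q)(1-q^3)}\Bigl(\frac{1+q}{1-q^3}\Bigr)^{n-1}=\frac{\Pi(q)}{1-q^2}\Bigl(\frac{1+q}{1-q^3}\Bigr)^n.$$
This is the number of Pixton's relations of degree $2d$. They lie in the image of $K^{2d}$. So when they are independent, $K^{2d}$ injects and they are a basis of its image. By \eqref{les} this proves the theorem for $n\ge1$.

For $n=0$, let $\pi:\M_{g,1}\to\M_g$ be the projection. The operation $\pi_*(\psi\,\cdot)$ is $2g-2$ times a left inverse of $\pi^*$, both in cohomology and on polynomials. The generating series on $\M_{g,1}$ is $Z\Phi_a(\psi)/\Psi(\psi)$, where $Z$ is the series for $\M_g$. The operation sends it to $-\partial Z/\partial\xi_a$ if $a>0$, and to $(2g-2+\sum\xi_b\,\partial/\partial\xi_b)Z$ if $a=0$. So it sends Pixton's relations to multiples of Pixton's relations, and all assertions descend to $\M_g$.
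\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal C_g^s$ be the $s$-fold fibre power of the universal curve. It is stratified by spaces $\M_{g,P}$, where $P$ is a partition of $\{1,\dots,s\}$. Add the strata in order of codimension, and apply Theorem \ref{moduli} in the Gysin sequences. In even degrees $\le g-1$ we find that $H^\bullet(\mathcal C^s_g)$ is spanned by products of $\kappa$-classes, $\psi$-classes and diagonals. In odd degrees $<M(g)$ it vanishes. By \cite[Section 3]{L}, $H^k(\G_g;\Sl)$ is a quotient of $H^{k+s}(\mathcal C_g^s)$, and the image of those products is the image of $\phi$. This proves (i) and (ii).

In degrees $2d\le M(g)$ the Gysin sequences split. So, as a representation of $\Sy_s$, $H^{2d}(\mathcal C^s_g)$ is the sum over the strata of the polynomial classes minus Pixton's relations. The relations are counted by the coefficient of $q^{3d-g-1}$ in $\Pi(q)/(1-q^2)$ times the series of all admissibly labelled partitions. A part $I$ has weight $a_I+3(|I|-1)$ here, since raising the degree by two raises the weight by three.

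By Deligne's degeneration theorem and Weyl's decomposition of $V_g^{\otimes s}$, used as in \cite[Section 3]{L}, the cohomology of the $\mathcal C^s_g$ arises from the cohomology with values in traceless tensors, twisted by the sign character, by freely adjoining singletons of degree $0$, singletons of degree $2$ and pairs of degree $2$. In the representation ring of all symmetric groups this is multiplication by an invertible series. Dividing by it removes the labels $0$ and $3$ on singletons and the label $0$ on pairs. The polynomial classes then give the source of $\phi$, and the relations give the series in (iii).
\end{proof}

\begin{thebibliography}{99}

\bibitem{BN} D. Bar-Natan, \emph{Khovanov's homology for tangles and cobordisms}, Geom. Topol. 9 (2005).

\bibitem{Be} O. Bergvall, \emph{Relations in the tautological ring of the universal curve}, arXiv:2007.15972.

\bibitem{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).

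\bibitem{CDT} F. Calegari, V. Dimitrov and Y. Tang, \emph{The unbounded denominators conjecture}, arXiv:2109.09040.

\bibitem{F} C. Faber, \emph{A conjectural description of the tautological ring of the moduli space of curves}, arXiv:math/9711218.

\bibitem{GKRW} S. Galatius, A. Kupers and O. Randal-Williams, \emph{$E_2$-cells and mapping class groups}, Publ. Math. IH\'ES 130 (2019).

\bibitem{H} J. Harer, \emph{Stability of the homology of the mapping class groups of orientable surfaces}, Ann. of Math. 121 (1985).

\bibitem{K} N. Kawazumi, \emph{On the stable cohomology algebra of extended mapping class groups for surfaces}, Adv. Stud. Pure Math. 52 (2008).

\bibitem{KM} N. Kawazumi and S. Morita, \emph{The primary approximation to the cohomology of the moduli space of curves and cocycles for the Mumford--Morita--Miller classes}, University of Tokyo preprint 2001-13.

\bibitem{KRW} A. Kupers and O. Randal-Williams, \emph{On the cohomology of Torelli groups}, Forum Math. Pi 8 (2020).

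\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{L} E. Looijenga, \emph{Stable cohomology of the mapping class group with symplectic coefficients and of the universal Abel--Jacobi map}, J. Algebraic Geom. 5 (1996).

\bibitem{MW} I. Madsen and M. Weiss, \emph{The stable moduli space of Riemann surfaces: Mumford's conjecture}, Ann. of Math. 165 (2007).

\bibitem{MPPR} J. Miller, P. Patzt, D. Petersen and O. Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem{MM} J. Milnor and J. Moore, \emph{On the structure of Hopf algebras}, Ann. of Math. 81 (1965).

\bibitem{PPZ} R. Pandharipande, A. Pixton and D. Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).

\bibitem{PTY} D. Petersen, M. Tavakol and Q. Yin, \emph{Tautological classes with twisted coefficients}, arXiv:1705.08875.

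\bibitem{P} A. Pixton, \emph{Conjectural relations in the tautological ring of $\overline{\mathcal M}_{g,n}$}, arXiv:1207.1918.

\bibitem{RW} O. Randal-Williams, \emph{A chromatic approach to homological stability}, arXiv:2508.20629.

\bibitem{W} N. Wahl, \emph{Homological stability for mapping class groups of surfaces}, Handbook of Moduli III, 2013; arXiv:1006.4476.

\end{thebibliography}

\end{document}
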